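\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ce}{\operatorname{cr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\hofib}{\operatorname{hofib}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\title{Cross effects and pulling apart surfaces in 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for any number of maps from closed surfaces, or finite $2$-complexes, to an arbitrary smooth $4$-manifold to be homotopic to maps with pairwise disjoint images: their products must lift coherently to the configuration spaces of the manifold. For spheres this yields a complete sequence of obstructions whose indeterminacy comes from the second homotopy group. Complete obstructions in arbitrary $4$-manifolds were known for at most three spheres. We also show that the problem is undecidable, even for spheres in simply connected $4$-manifolds. The proof of the criterion combines connectivity estimates for cross effects with finger moves.
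\end{abstract}
\maketitle

\section{Introduction}
A basic question of geometric topology is whether several maps into a manifold can be \emph{pulled apart}, that is, deformed until their images are pairwise disjoint. For $n$-spheres in a $2n$-manifold with $n\geq3$, the Whitney trick reduces it to Wall's intersection numbers. For $n=2$ this answer remains correct for two spheres, but a secondary obstruction appears for three. Schneiderman and Teichner \cite{ST14} studied the general case using Whitney towers. They point out that useful necessary and sufficient conditions for four or more spheres in an arbitrary $4$-manifold are not known. They propose to look for a complete sequence of obstructions, and with it a procedure for deciding the question.

In this paper we give such a condition for any number of components. Let $X$ be a connected smooth $4$-manifold without boundary and let $K_1,\dots,K_m$ be compact polyhedra of dimension $\leq2$. Write $\hat K_j$ for the cone on $K_j$, and $D_i\subset\prod_j\hat K_j$ for the set of points $u$ with $u_i\in K_i$. We compare two notions.
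\begin{itemize}
\item A \emph{link map} is a collection of maps $A_i:K_i\to X$ with pairwise disjoint images.
\item A \emph{formal link map} is a collection of maps $f_i:D_i\to X$ such that $f_i(u)\neq f_j(u)$ whenever $i\neq j$ and $u\in D_i\cap D_j$.
\end{itemize}
A link map gives a formal one by $f_i(u)=A_i(u_i)$. Formal link maps model the homotopy coherent families of maps $\prod_{i\in S}K_i\to\Conf(S,X)$ into configuration spaces, for $S\subset\{1,\dots,m\}$. Their existence is therefore a question of obstruction theory.

Our starting point is an idea of Buryak \cite{Bur}. He regards a space of links as a cubical diagram under deletion of components, and converts a degree estimate for its cross effects into a generation theorem. In that estimate a component of dimension $q$ in $\mathbb R^d$ contributes $d-q-2$. For surfaces in a $4$-manifold this is zero. We therefore delete cells instead of components, so that edges and vertices still make a positive contribution.

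The proof has three steps. The first is a generation theorem for functors on $2$-dimensional polyhedra which satisfy this estimate. The second applies it to the map from the complement of a link map to its formal analogue. We find that the relative $\pi_2$ is generated by cross effects of two $2$-cells \emph{of the same component}. The third step kills these generators by finger moves, which create only self-intersections. We obtain the following.

\begin{theorem}[Theorem \ref{thm:main}]\label{A}
Every formal link map is homotopic, through formal link maps, to a link map. In particular, maps $A_i:K_i\to X$ can be pulled apart if and only if the maps $u\mapsto A_i(u_i)$ are homotopic to the components of a formal link map.
\end{theorem}

For spheres, put $\pi=\pi_1X$ and let $\Lambda_n$ be the direct sum of $n!\binom m{n+2}$ copies of $\Z[\pi^{n+1}]$. The obstruction to extending a coherent family from subsets of size $\leq n+1$ to subsets of size $n+2$ lies in $\Lambda_n$. Let $O_n(A)\subset\Lambda_n$ be the set of its values.

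\begin{theorem}[Theorems \ref{thm:obs} and \ref{thm:ind}]\label{B}
The sets $O_n(A)$ are homotopy invariants of the based spheres $A_1,\dots,A_m$. The spheres can be pulled apart if and only if $0\in O_n(A)$ for $0\leq n\leq m-2$. Every element of $O_n(A)$ is reached by varying the earlier choices only through the groups $\Lambda_k\otimes\pi_2(X)^{\oplus(k+1)}$ with $k<n$.
\end{theorem}

A separate argument shows that no criterion can be made into an algorithm, even when the fundamental group plays no role.

\begin{theorem}[Theorem \ref{thm:undec}]\label{C}
Let $X_L$ be obtained from $B^4$ by attaching $2$-handles along a framed link $L$. No algorithm decides, given $L$ and finitely many classes in $\pi_2X_L$, whether these classes can be pulled apart.
\end{theorem}

\subsection{Existing literature}
The case of two spheres is due to Kobayashi \cite{Kob}. Three spheres were treated by Matsumoto \cite{Mat} and Yamasaki \cite{Yam} for simply connected $X$, and by Schneiderman and Teichner \cite{ST01} in general. For more spheres, \cite{ST14} translates the problem into the existence of a Whitney tower. It solves the problem in several cases, including parallel spheres in simply connected manifolds, spheres with algebraic duals, certain manifolds $X_L$, and after stabilisation by $S^2\times S^2$. It also finds quadratic Diophantine equations in the case of four spheres, which suggested Theorem \ref{C}.

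The group $\Lambda_n$ is isomorphic to the target of the Whitney tower invariant $\lambda_n$ \cite[Remark 5]{ST14}, and Theorem \ref{B} has the form predicted in \cite[Conjecture 15]{ST14}. That conjecture is phrased in terms of $\lambda_n$. We do not identify our obstruction classes with $\lambda_n$, so we do not claim it in that wording.

Configuration space invariants of link maps go back to Koschorke \cite{Kos97,Kos03}. Formal link maps model the multilinear stage of the multivariable manifold calculus of Munson and Voli\'c \cite{MV}; see also \cite{Mun}. Relations between such towers and Whitney disks or gropes were found by Arone and Krushkal \cite{AK} and by Kosanovi\'c \cite{Kosa}. Our splitting of cells is the handle splitting of Goodwillie and Weiss \cite{GW}. The use of finger moves to improve a complement is due to Casson \cite{Cas}, and was applied to link maps by Krushkal and Teichner \cite{KT}. The obstruction used for Theorem \ref{C} is a Massey product, as in Kojima's work \cite{Koj}, and the equations we encode are those of \cite{CKMVW}.

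\subsection{Structure of the paper}
Section \ref{s:fun} introduces cross effects indexed by cells and proves the generation theorem. It involves no manifolds. Section \ref{s:rec} fixes notation and recalls the results we use. Section \ref{s:link} is devoted to $2$-complexes and proves Theorem \ref{A}. Section \ref{s:sph} specialises to spheres and proves Theorems \ref{B} and \ref{C}.

\section{Functors on polyhedra}\label{s:fun}
Fix a compact polyhedron $K=K_1\sqcup\dots\sqcup K_k$ of dimension $\leq2$. The points of $K_j$ are said to have \emph{colour} $j$. The letter $J$ denotes a compact subpolyhedron of $K$, and $J_j=J\cap K_j$. We call $J$ \emph{small} if it has at most one point of each colour.

\subsection{Cross effects}
\begin{definition}
A \emph{$K$-functor} is a contravariant functor $F$ from the poset of compact subpolyhedra of $K$ to pointed spaces, such that $F(J)\to F(J')$ is a weak equivalence whenever $J$ collapses to $J'$.
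\end{definition}

\begin{definition}
A \emph{cell} of $J$ is an open subset $e\subset J$ which is the interior of a PL ball $\bar e\subset J$. For a finite set $E$ of disjoint cells, the \emph{cross effect} $\ce_EF(J)$ is the total homotopy fiber of the cube
\[
E'\longmapsto F\Bigl(J\sm\bigcup_{e\in E'}e\Bigr),\qquad E'\subset E.
\]
The \emph{weight} of $E$ is $w(E)=\sum_{e\in E}(2-\dim e)$.
\end{definition}

Thus $\ce_\emptyset F=F$. We write $\ce_{E,d}$ for $\ce_{E\cup\{d\}}$. If $J$ is triangulated, we can pass to any subcomplex by removing open simplices in order of decreasing dimension. Each of them is a cell at the time of its removal.

A cell $e$ of positive dimension can be \emph{split} along an equator as $e=e'\sqcup c\sqcup e''$. Here $e'$ and $e''$ are cells of $J$, and $c$ is a cell of $J\sm(e'\cup e'')$ of dimension $\dim e-1$.

\begin{lemma}\label{lem:seq}
Let $e$ be a cell of $J$ disjoint from the cells of $E$. There is a homotopy fiber sequence
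\begin{equation}\label{remove}
\ce_{E,e}F(J)\to\ce_EF(J)\to\ce_EF(J\sm e).
\end{equation}
If $e=e'\sqcup c\sqcup e''$ is split, there is also a homotopy fiber sequence
\begin{equation}\label{split}
\ce_{E,e',e''}F(J)\to\ce_{E,e}F(J)\to\Omega\ce_{E,c}F(J\sm(e'\cup e'')).
\end{equation}
Up to natural weak equivalences, both are natural in the parts of $J$ of the other colours. The first map of \eqref{split} commutes with the maps to $\ce_EF(J)$.
\end{lemma}
\begin{proof}
The first sequence expresses a total fiber as an iterated fiber. For the second it suffices to treat $E=\emptyset$ and then take total fibers. By \eqref{remove} we have a fiber sequence
\[
\ce_{e',e''}F(J)\to\ce_{e'}F(J)\to\ce_{e'}F(J\sm e'').
\]
Since $J\sm e'$ collapses to $J\sm e$, the natural map $\ce_{e'}F(J)\to\ce_eF(J)$ is a weak equivalence. Since $J\sm e''$ also collapses to $J\sm e$, the composite
\[
F(J\sm e'')\to F(J\sm(e'\cup e''))\to F(J\sm e)
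\]
is a weak equivalence. So the fiber of its first map is the loop space of the fiber of its second map.
\end{proof}

\subsection{Connectivity}
\begin{definition}
A $K$-functor $F$ is \emph{admissible} if $\ce_EF(J)$ is $w(E)$-connected for all $J$ and $E$. In particular, every $F(J)$ is then path connected.
\end{definition}

\begin{proposition}\label{prop:conn}
Suppose that $\ce_EF(J)$ is $w(E)$-connected whenever $J$ is small, and whenever $E$ contains two cells of the same colour. Then $F$ is admissible.
\end{proposition}
\begin{proof}
We prove, by induction on $j$, the estimate for all $J$ such that $J_i$ has at most one point for $i>j$. The case $j=0$ is a hypothesis. In the inductive step we may assume that $E$ has at most one cell of colour $j$.

Suppose that it has one, say $e$, and use a second induction on $\dim e$. If $e$ is a point, remove the simplices of $J_j\sm e$ one at a time using \eqref{remove}. Each fiber involves two cells of colour $j$, so it is $w(E)$-connected. At the end $J_j=e$, and the first induction applies. If $\dim e>0$, split $e$ and use \eqref{split}. The fiber again involves two cells of colour $j$ and has weight at least $w(E)$. By the second induction, the base is the loop space of a $(w(E)+1)$-connected space.

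If $E$ has no cell of colour $j$, remove all simplices of $J_j$ using \eqref{remove}. The fibers are covered by the previous paragraph, and at the end the first induction applies.
\end{proof}

\subsection{Generation in arity two}
\begin{lemma}\label{lem:removal}
Let $F$ be admissible and let $J'$ be a subcomplex of a triangulation of $J$. Let $E$ be a set of disjoint $2$-cells of $J$ with closures in $J'$. Then
\[
\pi_1\ce_EF(J)\to\pi_1\ce_EF(J')
\]
is onto. Its kernel is generated by the images of the groups $\pi_1\ce_{E,d}F(J)$, where $d$ runs over the open $2$-simplices not in $J'$.
\end{lemma}
\begin{proof}
Remove one simplex $d$ at a time. The fiber in \eqref{remove} is connected, and it is simply connected if $\dim d\leq1$. This gives surjectivity. When a $2$-simplex $d$ is removed from an intermediate complex $J''$, the kernel is the image of $\pi_1\ce_{E,d}F(J'')$. By the surjectivity just proved, this group is a quotient of $\pi_1\ce_{E,d}F(J)$.
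\end{proof}

\begin{proposition}\label{prop:gen}
Let $F$ be admissible and weakly contractible on small subpolyhedra. Then $\pi_1F(J)$ is generated by the images of the groups $\pi_1\ce_{d,d'}F(J)$, where $d,d'$ are disjoint $2$-cells of $J$ of the same colour.
\end{proposition}
\begin{proof}
We use induction on the number $k$ of colours, the case $k=0$ being trivial. Let $N\subset\pi_1F(J)$ be the subgroup generated by these images. Triangulate $J$. By Lemma \ref{lem:removal} with $J'=\emptyset$, it suffices to show that $\pi_1\ce_eF(J)$ maps into $N$ for each open $2$-simplex $e$. We may assume that $e$ has colour $k$.

Split $e=e'\sqcup c\sqcup e''$ and then $c=c'\sqcup v\sqcup c''$, so that $v$ is a point. For $I\subset K_1\sqcup\dots\sqcup K_{k-1}$ put
\[
F'(I)=\Omega^2\ce_vF(I\sqcup v).
\]
Since $v$ has weight $2$, the functor $F'$ satisfies the hypotheses with $k-1$ colours. Restriction and \eqref{split} give a composite $\theta$, natural in $I$:
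\begin{align*}
\ce_eF(I\sqcup J_k)&\to\ce_eF(I\sqcup\bar e)\to\Omega\ce_cF(I\sqcup(\partial\bar e\cup c))\\
&\to\Omega^2\ce_vF(I\sqcup\partial\bar e\sqcup v)\to F'(I).
\end{align*}
Take $I=J\sm J_k$ and consider the four maps on $\pi_1$.
\begin{enumerate}
\item By Lemma \ref{lem:removal} the first is onto. Its kernel is generated by images of groups $\pi_1\ce_{e,d}F(J)$ with $d$ a $2$-cell of colour $k$.
\item The second has the connected fiber $\ce_{e',e''}F(I\sqcup\bar e)$, so it is onto. By Lemma \ref{lem:removal}, its kernel is the image of $\pi_1\ce_{e',e''}F(J)$.
\item The fiber of the third is the loop space of a cross effect indexed by $\{c',c''\}$, which has weight $2$. So the third is an isomorphism.
\item The fourth removes the edges and vertices of $\partial\bar e$. Each fiber is the double loop space of a cross effect of weight at least $3$. So the fourth is an isomorphism.
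\end{enumerate}
Hence $\pi_1\theta$ is onto and its kernel maps into $N$. Adding two disjoint $2$-cells $d,d'$ of $I$ changes none of the weights. The same argument therefore shows that
\[
\pi_1\ce_{e,d,d'}F(J)\to\pi_1\ce_{d,d'}F'(I)
\]
is onto.

Let $x\in\pi_1\ce_eF(J)$. By induction, $\theta(x)$ is a product of elements coming from groups $\pi_1\ce_{d,d'}F'(I)$ with $d,d'$ of the same colour. Lift each of them to $\pi_1\ce_{e,d,d'}F(J)$, and let $y\in\pi_1\ce_eF(J)$ be the product of the images of the lifts. The map $\ce_{e,d,d'}F(J)\to F(J)$ factors through $\ce_{d,d'}F(J)$, so $y$ maps into $N$. So does $xy^{-1}$, which lies in the kernel of $\pi_1\theta$.
\end{proof}

\section{Recollection on complements and Whitney towers}\label{s:rec}
\subsection{Setting}
Let $X$ be a connected smooth $4$-manifold with its induced PL structure. If $X$ has boundary, we work in its interior. For finite complexes $K_1,\dots,K_k$ and $S\subset\{1,\dots,k\}$ put
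\[
D=\prod_j\hat K_j,\qquad D_S=\{u\in D\mid u_j\in K_j\text{ for all }j\in S\},\qquad\partial D_S=\bigcup_{S'\supsetneq S}D_{S'}.
\]
The cone on the empty set is a point. A formal link map is the same as a map of cubes $D_S\to\Conf(S,X)$. A \emph{link homotopy} is a path of link maps. We use throughout that the maps which forget points of a configuration are fiber bundles \cite{FN}.

\subsection{Excision}
Let $K\subset X$ be a compact subpolyhedron of dimension $\leq2$, and choose a base point $x_0\in X\sm K$.

\begin{lemma}\label{lem:C}
The functor $C(J)=X\sm J$ is an admissible $K$-functor.
\end{lemma}
\begin{proof}
If $J$ collapses to $J'$, a regular neighbourhood of $J$ is also one of $J'$ \cite[Chapter 3]{RS}. Both complements then deformation retract onto its exterior.

By general position $C(J)$ is connected, and $C(J)\to C(J\sm e)$ is $(3-\dim e)$-connected for every cell $e$. The cube defining $\ce_EC(J)$ consists of unions of the open sets $C(J)\cup e$, any two of which meet in $C(J)$. It is therefore strongly homotopy cocartesian. By \cite[Theorem 2.3]{Goo}, such a cube with $k_e$-connected initial maps is $(1+\sum(k_e-1))$-cartesian. Here this number is $1+w(E)$.
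\end{proof}

We also need the first homotopy group of a cross effect of two $2$-cells.

\begin{proposition}[{\cite[Section 3]{BL}}]\label{prop:BL}
Let $Y$ be the union of path connected open sets $Y_1,Y_2$ with path connected intersection $Y_0$. Suppose that the pairs $(Y_i,Y_0)$ are $1$-connected. Then the generalised Whitehead product gives an isomorphism from the non-abelian tensor product $\pi_2(Y_1,Y_0)\otimes\pi_2(Y_2,Y_0)$ to the triad group $\pi_3(Y;Y_1,Y_2)$.
\end{proposition}

The triad group is $\pi_1$ of the total fiber of the square of inclusions. The tensor product is generated by symbols $a\otimes b$, subject to
\[
aa'\otimes b=({}^aa'\otimes{}^ab)(a\otimes b),\qquad a\otimes bb'=(a\otimes b)({}^ba\otimes{}^bb'),
\]
where all actions are through $\pi_1Y_0$. To generate it, it therefore suffices to let $a$ and $b$ run over generating sets which are closed under inversion and under the action of $\pi_1Y_0$.

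\subsection{Finger moves}\label{ss:finger}
Let $U$ be a $4$-ball and let $\delta,\delta'\subset U$ be the standard disjoint disks bounding the two-component unlink. The \emph{finger move} pushes $\delta$ through $\delta'$ along the standard arc between them. It replaces $\delta$ by $\varphi_1(\delta)$, where $\varphi_t$ is an isotopy of $U$ which starts at the identity and is fixed near $\partial U$. Its effect on the fundamental group of the complement is to make the two meridians commute \cite{Cas}. Thus
\[
\pi_1\bigl(U\sm(\varphi_1(\delta)\cup\delta')\bigr)\cong\Z^2,
\]
with basis the meridians.

\subsection{Whitney towers}\label{ss:towers}
This subsection is used only in Section \ref{ss:undec}, where $X$ is simply connected. A \emph{tree} is unitrivalent, with cyclically oriented trivalent vertices and labelled leaves. For rooted trees $I,I'$ we write $(I,I')$ for their bracket and $\langle I,I'\rangle$ for the tree obtained by joining their roots.

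Each unpaired intersection in a Whitney tower $\mathcal W$ has a signed tree. If $\mathcal W$ is a non-repeating tower of order $n$, then $\lambda_n(\mathcal W)$ is the sum of its trees with $n+2$ leaves and distinct labels, modulo the antisymmetry and Jacobi relations. Every tower of order $n$ gives a non-repeating tower of order $n$.

\begin{proposition}[{\cite[Theorems 4 and 6]{ST14}}]\label{prop:ST}
If $m$ spheres admit a non-repeating Whitney tower $\mathcal W$ of order $n$ with $\lambda_n(\mathcal W)=0$, then they admit one of order $n+1$. If they admit one of order $m-1$, then they can be pulled apart.
\end{proposition}

\begin{proposition}[{\cite[Section 3]{CST12}, \cite{CST14}}]\label{prop:bing}
Let $\epsilon t$ be a signed tree with distinct labels. Iterated Bing doubling of a Hopf link gives a Brunnian link bounding zero-framed disks in $B^4$. These disks support a framed Whitney tower whose only unpaired intersection has signed tree $\epsilon t$. Modulo longer commutators, the longitude of the component $h$ is the $\epsilon$-th power of the commutator of meridians obtained by rooting $t$ at $h$.
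\end{proposition}

The last statement is only needed up to a sign depending on the number of leaves.

\section{Link maps of 2-complexes}\label{s:link}
We construct a link map one component at a time. The next component of a formal link map takes values in a formal version of the complement of the previous ones. We compare this space with the actual complement.

\subsection{Structure maps}
\begin{lemma}\label{lem:carry}
Let $T$ be a finite complex, and let $f^t_j:D_j\times T\to X$, for $t\in[0,1]$, be a homotopy of families of formal link maps. Let $g:D\times T\to X$ differ from $f^0_j$ at every point of $D_j\times T$, for all $j$. Then $g$ extends to a homotopy $g^t$ with the same property with respect to $f^t$.
\end{lemma}
\begin{proof}
Construct $g^t$ on $D_S\times T$ by decreasing induction on $S$. Each step is a homotopy lifting problem, relative to $\partial D_S\times T$, for the bundle $\Conf(S\sqcup\{*\},X)\to\Conf(S,X)$.
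\end{proof}

\begin{definition}
The \emph{formal complement} of a link map $B:K_1\sqcup\dots\sqcup K_k\to X$ is the space
\[
\Phi(B)=\{g:D\to X\mid g(u)\neq B_j(u_j)\text{ whenever }u_j\in K_j\}.
\]
The constant maps in it form the complement $C(B)=X\sm B(K)$. For $J\subset K$ we write $\Phi(J)$ for $\Phi(B|_J)$. These spaces are pointed at a fixed $x_0\in C(B)$.
\end{definition}

\begin{lemma}\label{lem:Phi}
The formal complement has the following properties.
\begin{enumerate}
\item Restriction to a subcomplex is a Serre fibration.
\item A colour preserving cellular homotopy equivalence $h:K'\to K$ induces a weak equivalence $\Phi(B)\to\Phi(Bh)$.
\item If $e,e'$ are disjoint cells of $J$ of the same colour, the square defining $\ce_{e,e'}\Phi(J)$ is homotopy cartesian.
\item If $J$ is small, then $X\sm B(J)\to\Phi(J)$ is a homotopy equivalence.
\end{enumerate}
If $K$ is a polyhedron of dimension $\leq2$, then $\Phi$ is an admissible $K$-functor.
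\end{lemma}
\begin{proof}
Let $K'\subset K$ be a subcomplex and let $D'_S\subset D_S$ be the corresponding subspaces. On $D_S$, an element of $\Phi(B)$ is a section of the bundle with fiber $X\sm\{B_j(u_j)\mid j\in S\}$. We solve lifting problems by decreasing induction on $S$, each time relative to $D'_S\cup\partial D_S$. This proves (1).

If $K'\subset K$ is a homotopy equivalence, then so are $D'_S\subset D_S$ and $\partial D'_S\subset\partial D_S$, and hence so is $D'_S\cup\partial D_S\subset D_S$. The same induction then shows that restriction is a trivial fibration. Applying this to both ends of the mapping cylinder of $h$ proves (2).

The square in (3) is a strict pullback, since the cones on $J_j\sm e$ and $J_j\sm e'$ cover the cone on $J_j$. By (1) it is a homotopy pullback. In (4) the domain is a cube, and the conditions are imposed on the faces through one corner. The linear contraction to that corner preserves these faces, so it deforms $\Phi(J)$ onto the constant maps.

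By (2), $\Phi$ is a $K$-functor. By (3), its cross effects with a repeated colour are weakly contractible. On small subpolyhedra the estimate follows from (4) and Lemma \ref{lem:C}. Now apply Proposition \ref{prop:conn}.
\end{proof}

\subsection{Comparison of the two complements}
In this subsection $B$ is the inclusion of a compact subpolyhedron $K=K_1\sqcup\dots\sqcup K_k$ of dimension $\leq2$. We abbreviate $C=C(K)$ and $\Phi=\Phi(K)$.

Consider an embedded arc which joins interior points of $2$-simplices of the same $K_j$. Assume that it is normal to $K_j$ at its ends and otherwise disjoint from $K$. A thin neighbourhood $U$ of it is a ball which meets $K$ in two disks $\delta,\delta'$ as in Section \ref{ss:finger}. We call $U$ a \emph{finger ball}, and put
\[
U^\sharp=\{\omega:[-1,1]\to U\mid\omega(-1)\notin\delta,\ \omega(1)\notin\delta'\}.
\]
The constant paths form the subspace $U\sm K$. Choose $\chi:\hat K_j\to[-1,1]$ equal to $-1$ on $\delta$ and to $1$ on $\delta'$. The formula
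\begin{equation}\label{chi}
\omega\longmapsto\bigl(u\mapsto\omega(\chi(u_j))\bigr)
\end{equation}
defines a map of pairs $(U^\sharp,U\sm K)\to(\Phi,C)$. The possible $\chi$ form a convex set, so the choice does not matter up to homotopy.

\begin{definition}
A \emph{finger class} of $U$ is an element of $\pi_2(\Phi,C)$ obtained from $\pi_2(U^\sharp,U\sm K)$ by applying \eqref{chi} and moving the base point to $x_0$ along a path in $C$.
\end{definition}

\begin{proposition}\label{prop:finger}
The pair $(\Phi,C)$ is $1$-connected. Any finite subset of $\pi_2(\Phi,C)$ lies in the subgroup generated by the finger classes of finitely many disjoint finger balls.
\end{proposition}
\begin{proof}
Consider the $K$-functor $R(J)=\hofib(C(J)\to\Phi(J))$. By Lemma \ref{lem:Phi}, it is weakly contractible on small $J$, and $\ce_ER\simeq\ce_EC$ whenever $E$ has a repeated colour. By Lemma \ref{lem:C} and Proposition \ref{prop:conn}, it is admissible. Thus $R(K)$ and $\Phi$ are connected, which is the first claim.

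By Proposition \ref{prop:gen}, the group $\pi_2(\Phi,C)=\pi_1R(K)$ is generated by the images of $\pi_1\ce_{e,e'}R(K)$, where $e,e'$ are $2$-cells of the same colour $j$. Shrinking a $2$-cell does not change this image, since an annulus collapses to a boundary circle. So we may assume that $\bar e$ and $\bar e'$ are disjoint and lie in open $2$-simplices.

We first describe this image. Let $C^\sharp$ and $\Phi^\sharp$ be the homotopy pullbacks of
\[
F(K\sm e')\to F(K\sm(e\cup e'))\leftarrow F(K\sm e)
\]
for $F=C$ and $F=\Phi$. Explicitly,
\[
C^\sharp=\{\omega:[-1,1]\to C\cup e\cup e'\mid\omega(-1)\notin e,\ \omega(1)\notin e'\}.
\]
The map $\Phi\to\Phi^\sharp$ is a weak equivalence. Hence the image in question is the image of $\pi_2(C^\sharp,C)$ in $\pi_2(\Phi^\sharp,C)\cong\pi_2(\Phi,C)$.

Formula \eqref{chi}, with $\chi=-1$ on $e$ and $\chi=1$ on $e'$, defines a map $C^\sharp\to\Phi$. We claim that its composite with $\Phi\to\Phi^\sharp$ is homotopic, relative to $C$, to the canonical map. An element of $\Phi^\sharp$ is a map to $X$ from a double mapping cylinder of three products of cones. Both maps have the form $\omega\mapsto\omega\circ h$, for a function $h$ from this cylinder to $[-1,1]$ which is $-1$ where $u_j\in e$ and $1$ where $u_j\in e'$. Every such $h$ defines a map $C^\sharp\to\Phi^\sharp$, and these functions form a convex set. This proves the claim.

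Now $\pi_2(C^\sharp,C)$ is the triad group $\pi_3(C\cup e\cup e';C\cup e,C\cup e')$. By transversality, $\pi_2(C\cup e,C)$ is generated by the oriented meridian disks of $e$, joined to $x_0$ by paths in $C$. The same holds for $e'$. By Proposition \ref{prop:BL} and the remark after it, the triad group is generated by Whitehead products of two such disks.

The two paths to the disks compose to a path from $e$ to $e'$. By general position we may deform it to an embedded arc, with finger ball $U$. Both disks then come from the triad $(U;U\sm\delta',U\sm\delta)$, with base point moved along one and the same path. By naturality, their Whitehead product comes from $\pi_2(U^\sharp,U\sm K)$, so it maps to a finger class. Finitely many such arcs can be made disjoint from each other and from $x_0$, again by general position.
\end{proof}

\subsection{Pulling apart}
\begin{proposition}\label{prop:key}
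Let $K$ and $T$ be compact polyhedra of dimension $\leq2$. Let $B:K\to X$ be a link map and let $g:T\to\Phi(B)$ be a map. Then there are a link homotopy $B^t$ and a continuous family $g^t:T\to\Phi(B^t)$, starting at $B$ and $g$, such that $g^1(T)\subset C(B^1)$.
\end{proposition}
\begin{proof}
We first reduce to the case of an inclusion. By Lemma \ref{lem:carry} we may perturb $B$ to a PL map in general position. It is then an embedding except for finitely many double points. Form $K^+$ from $K$ by adding an edge between the two preimages of each double point, and extend $B$ to a map $B^+$ which is constant on these edges. Then $K^+\to B(K)$ is a homotopy equivalence. Write $\iota$ for the inclusion of $B(K)$ and consider
\[
\Phi(\iota)\to\Phi(B^+)\to\Phi(B).
\]
By Lemma \ref{lem:Phi} the first map is a weak equivalence. The second removes cells of weight $1$, so by admissibility it is a map of connected spaces with simply connected fiber. Hence $g$ lifts to $\Phi(\iota)$ up to homotopy. A solution for $\iota$ gives one for $B$ by precomposition. So we may assume that $B$ is an inclusion.

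By Proposition \ref{prop:finger} we may assume that $g$ maps the $1$-skeleton of $T$ to $C$. We may also choose disjoint finger balls $U_1,\dots,U_r$ whose finger classes generate a subgroup containing the classes of all $2$-cells of $T$. Let $B^t$ perform the finger moves in these balls simultaneously. This is a link homotopy, since each ball meets only one colour.

Let $U_a^\sharp(t)$ be defined like $U_a^\sharp$, with $\varphi_t(\delta)$ in place of $\delta$. Let $Z^t$ be the double mapping cylinder of
\[
C\sm\bigcup_a\operatorname{int}U_a\longleftarrow\coprod_a(\partial U_a\sm K)\longrightarrow\coprod_aU_a^\sharp(t).
\]
Let $Z^t_0\subset Z^t$ be the subspace formed using only the constant paths, that is, the spaces $U_a\sm B^t(K)$. Formula \eqref{chi} gives a map $Z^t\to\Phi(B^t)$. It restricts to a homotopy equivalence $Z_0^t\to C(B^t)$.

After a homotopy, $g$ lifts to $Z^0_0$ on the $1$-skeleton of $T$. The image of $\pi_2(Z^0,Z_0^0)\to\pi_2(\Phi,C)$ contains all finger classes of the balls $U_a$, and hence the classes of the $2$-cells of $T$. Since $\pi_1Z^0_0\cong\pi_1C$, the chosen preimages have the required boundaries. Thus $g$ lifts up to homotopy to a map $T\to Z^0$.

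There are homeomorphisms $U_a^\sharp(0)\to U_a^\sharp(t)$ given by
\[
\omega\longmapsto\bigl(s\mapsto\varphi_{t\max(-s,0)}(\omega(s))\bigr).
\]
They fix the constant paths in $\partial U_a$, so they induce homeomorphisms $Z^0\to Z^t$. We obtain a continuous family $T\to Z^t\to\Phi(B^t)$.

It remains to compress $T\to Z^1$ into $Z^1_0$. Evaluation at the two ends gives
\[
U_a^\sharp(1)\simeq(U_a\sm\varphi_1(\delta))\times(U_a\sm\delta')\simeq S^1\times S^1.
\]
By Section \ref{ss:finger}, the inclusion $U_a\sm B^1(K)\to U_a^\sharp(1)$ is an isomorphism on $\pi_1$. Its target is aspherical, so it is $2$-connected. Homotopy pushouts preserve the connectivity of maps. Hence $Z_0^1\to Z^1$ is $2$-connected, and the compression exists because $\dim T\leq2$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $K_1,\dots,K_m$ be compact polyhedra of dimension $\leq2$. Every formal link map $(f_1,\dots,f_m)$ to $X$ is homotopic, through formal link maps, to a link map.
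\end{theorem}
\begin{proof}
We use induction on $m$. There is nothing to prove for $m=1$. The maps $f_1,\dots,f_{m-1}$ form a family of formal link maps of $K_1,\dots,K_{m-1}$, parametrised by the contractible space $\hat K_m$. By induction, this family is homotopic to the constant family at a link map $B$. By Lemma \ref{lem:carry} with $T=K_m$, the homotopy extends to $f_m$.

Now $f_m$ is a map $K_m\to\Phi(B)$. Proposition \ref{prop:key} gives a path $(B^t,g^t)$ of formal link maps. At its end, $g^1$ is a map from $K_m$ to the complement of $B^1$.
\end{proof}

The second statement of Theorem \ref{A} follows, because the projections $D_i\to K_i$ are homotopy equivalences.

\section{Link maps of spheres}\label{s:sph}
From now on every $K_i$ is $S^2$, and we write $K^S=\prod_{i\in S}K_i$. Fix distinct points $p_1,\dots,p_m\in X$ and assume that $A_i$ sends the base point to $p_i$.

\subsection{Obstructions}
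Replace the cube $S\mapsto\Conf(S,X)$ by a weakly equivalent cube $Z_S$ in which each map
\[
Z_S\to M_S=\lim_{V\subsetneq S}Z_V
\]
is a fibration. We leave it unchanged for $|S|\leq1$. The fiber $Q_S$ of this map is the cross effect of the configuration spaces on $S$.

\begin{lemma}\label{lem:Q}
Let $|S|=n+2\geq2$. Then $Q_S$ is $(2n+2)$-connected, and
\[
\pi_{2n+3}Q_S\cong\Z[\pi^{n+1}]^{\oplus n!},\qquad
\pi_{2n+4}Q_S\cong\pi_{2n+3}Q_S\otimes\bigl(\Z/2\oplus\pi_2(X)^{\oplus(n+1)}\bigr).
\]
The summand given by $\Z/2$ consists of the composites $z\eta$ with the suspended Hopf map.
\end{lemma}
\begin{proof}
Fix $i\in S$ and take fibers first in the direction which forgets the point $i$. This identifies $Q_S$ with the total fiber of the cube $V\mapsto X\sm\{p_j\mid j\in V\}$, for $V\subset S\sm\{i\}$. By Lemma \ref{lem:C} it is $(2n+2)$-connected. By the same lemma and \eqref{remove}, puncturing $X$ once more does not change its homotopy groups in degrees $\leq2n+4$. So we may assume that $X$ is punctured.

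The cube is then equivalent to $V\mapsto X\vee\bigvee_VS^3$. Its fibers over $X$ form the cube $V\mapsto\bigvee_V\Sigma^3(\Omega X)_+$. By the Hilton--Milnor theorem, $\Omega Q_S$ is a weak product indexed by the basic words which contain all $n+1$ letters. The $n!$ words of length $n+1$ each contribute $\Omega\Sigma^{2n+3}Y_+$, where $Y=(\Omega X)^{n+1}$. Longer words contribute loop spaces of $(2n+4)$-connected spaces. The two groups we need are in the stable range. They are therefore given by $\pi_0^s(Y_+)=H_0Y$ and $\pi_1^s(Y_+)=(H_0Y\otimes\Z/2)\oplus H_1Y$.
\end{proof}

\begin{definition}
Let $P_n(A)$ be the space of families $\xi_S:K^S\to Z_S$, for $|S|\leq n+1$, which commute with the projections and satisfy $\xi_{\{i\}}=A_i$.
\end{definition}

The space $P_0(A)$ is a point, and $P_{n+1}(A)\to P_n(A)$ is a fibration. To extend $\xi\in P_n(A)$, we need for each $S$ of size $n+2$ a section of a fibration over $K^S$ with fiber $Q_S$. The space $K^S$ is simply connected. It has one cell of dimension $2n+4$, and its other cells have dimension $\leq2n+2$. So there is a single obstruction
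\[
o(\xi)\in\bigoplus_{|S|=n+2}\pi_{2n+3}Q_S=\Lambda_n.
\]
If it vanishes, then $\bigoplus_S\pi_{2n+4}Q_S$ acts transitively on the homotopy classes of extensions. The coefficient groups for different $\xi$ are canonically identified, since the fiber of $M_S\to X^S$ over $(p_i)_{i\in S}$ is simply connected. We set $O_n(A)=\{o(\xi)\mid\xi\in P_n(A)\}$.

\begin{theorem}\label{thm:obs}
The set $O_n(A)$ depends only on the based homotopy classes of the spheres $A_i$. The spheres can be pulled apart if and only if $0\in O_n(A)$ for $0\leq n\leq m-2$.
\end{theorem}
\begin{proof}
A based homotopy of the $A_i$ extends to a homotopy of any $\xi$, and this preserves $o(\xi)$. This proves the first claim.

The cube $D_S$ is projectively cofibrant, since the inclusions $\partial D_S\subset D_S$ are inclusions of subcomplexes. It is weakly equivalent to the cube $K^S$. So formal link maps and maps of cubes $K^S\to Z_S$ are two models of the same derived mapping space. By Theorem \ref{thm:main}, the spheres can be pulled apart if and only if $P_{m-1}(A)\neq\emptyset$. Finally, $P_{n+1}(A)\neq\emptyset$ if and only if $0\in O_n(A)$.
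\end{proof}

\subsection{Indeterminacy}
We show that the summands $\Z/2$ of Lemma \ref{lem:Q} do not contribute to $O_n(A)$.

\begin{lemma}\label{lem:eta}
Let $\xi\in P_n(A)$, let $2\leq|S|\leq n+1$, and let $z\in\pi_{2|S|-1}Q_S$. There is $\xi'\in P_n(A)$ with $o(\xi')=o(\xi)$, such that $\xi'_V=\xi_V$ for $V\not\supset S$ and $\xi'_S$ differs from $\xi_S$ by $z\eta$.
\end{lemma}
\begin{proof}
Choose distinct $i,j\in S$ and keep $\xi_V$ fixed for all $V\not\supset\{i,j\}$. Among the sets containing $\{i,j\}$, consider the collections
\[
\mathcal V_1=\{V\mid |V|\leq n+1,\ V\not\supset S\},\qquad
\mathcal V_2=\{V\mid|V|\leq n+1\},\qquad
\mathcal V_3=\{V\mid|V|\leq n+2\}.
\]
Let $N_a\to K_i\times K_j$ be the fibration whose fiber over $y$ consists of the families of maps $\{y\}\times K^{V\sm\{i,j\}}\to Z_V$, for $V\in\mathcal V_a$, which are compatible with each other and with the fixed maps. The remaining part of $\xi$ is a section of $N_2$.

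Adjoining one set $V$ to a collection gives a fibration whose fiber is a space of sections over $K^{V\sm\{i,j\}}$ with fiber $Q_V$. This space of sections is $2$-connected, with third homotopy group $\pi_{2|V|-1}Q_V$. We adjoin $S$ to $\mathcal V_1$ first, and then the remaining sets of $\mathcal V_3$ in order of size. It follows that $z$ lifts to an element $\tilde z$ in $\pi_3$ of the fiber of $N_3\to N_1$.

Define $\xi'$ by changing the section $\xi$ on a small $4$-ball of $K_i\times K_j$ by the image of $\tilde z\eta$, keeping its projection to $N_1$ fixed. This changes $\xi_S$ by $z\eta$. The components of $o(\xi)$ with $V\not\supset\{i,j\}$ are unaffected. The other components form the obstruction to lifting the section from $N_2$ to $N_3$. This changes by the image of our class under the boundary map of that fibration. The image is zero, because the class comes from $N_3$.
\end{proof}

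For each $n$ and each path component of $P_n(A)$ with vanishing obstruction, choose a point and an extension of it. Let $\xi(\,)$ be the point of $P_0(A)$. Suppose that $\xi(b_0,\dots,b_{n-1})\in\pi_0P_n(A)$ is defined, and put
\[
\Theta_n(b_0,\dots,b_{n-1})=o(\xi(b_0,\dots,b_{n-1})).
\]
If this vanishes and $b_n\in\Lambda_n\otimes\pi_2(X)^{\oplus(n+1)}$, define $\xi(b_0,\dots,b_n)$ by acting with $b_n$ on the chosen extension.

\begin{theorem}\label{thm:ind}
The image of $\Theta_n$ is $O_n(A)$. In particular, the spheres can be pulled apart if and only if the system
\[
\Theta_0=0,\qquad\Theta_1(b_0)=0,\qquad\dots,\qquad\Theta_{m-2}(b_0,\dots,b_{m-3})=0
\]
has a solution.
\end{theorem}
\begin{proof}
Let $\xi\in P_n(A)$ and suppose that its image in $\pi_0P_k(A)$ is $\xi(b_0,\dots,b_{k-1})$ for some $k<n$. After a homotopy, its image in $P_{k+1}(A)$ differs from the chosen extension by an element $b_k+\sum_Sz_S\eta$. By Lemma \ref{lem:eta} we can cancel the terms $z_S\eta$ without changing $o(\xi)$ or the image in $P_k(A)$. The first claim follows by induction on $k$, and the second from Theorem \ref{thm:obs}.
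\end{proof}

\subsection{Undecidability}\label{ss:undec}
We encode systems of equations with integer coefficients of the form
\begin{equation}\label{dioph}
\sum_{1\leq r<s\leq k}T^p_{rs}(x_ry_s-x_sy_r)=c_p,\qquad p=5,\dots,m.
\end{equation}
Their solvability in integers $x_r,y_r$ is undecidable \cite[Section 2]{CKMVW}, by a reduction from Hilbert's tenth problem.

Consider a finite list of signed trees, each with at least three leaves and with distinct labels taken from a finite set $H$. For each tree, take the link of Proposition \ref{prop:bing} and add split unknots for the unused labels. Write the result as the closure of a string link. Let $L$ be the closure of the product of these string links, with the zero framing. Then $X_L$ has zero intersection form. Since $L$ is a band sum of the given links, the basis of $\pi_2X_L$ is represented by framed spheres $S_h$, for $h\in H$, which support a Whitney tower with the given list of trees.

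\begin{lemma}\label{lem:subst}
Let $\alpha_1,\dots,\alpha_m\in H$. Assign to every other label a finite, possibly empty, list of signed brackets $\pm(i,j)$ with $i\neq j$. Then the spheres $S_{\alpha_i}$ admit a Whitney tower whose trees are obtained from the given ones by replacing $\alpha_i$ by $i$, and every other label by a member of its list, in all possible ways.
\end{lemma}
\begin{proof}
Take one parallel copy of $S_h$ for each member of the list of $h$. Since the tower is framed, parallel copies of its Whitney disks form a tower on these spheres and the $S_{\alpha_i}$. It has one tree for each original tree and each choice of copies of its leaves; compare the proof of \cite[Theorem 11]{ST14}.

For a copy indexed by $\pm(i,j)$, do a finger move between $S_{\alpha_i}$ and $S_{\alpha_j}$ away from the rest of the tower. Tube the interior of the resulting small Whitney disk into the copy, with the orientation given by the sign. The disk stays framed because the copy is framed. In every tree, this replaces the leaf of that copy by $(i,j)$.
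\end{proof}

To the system \eqref{dioph} we associate the following manifolds of the form $X_L$.
\begin{itemize}
\item The manifold $X_3$ has labels $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_k$. For each $p\geq5$ its list contains, counted with signs, $T^p_{rs}$ copies of $\langle(\beta_r,\beta_s),\alpha_p\rangle$ and $-c_p$ copies of $\langle((\alpha_1,\alpha_2),(\alpha_3,\alpha_4)),\alpha_p\rangle$.
\item For $4\leq n\leq m-2$, the manifold $X_n$ has its own labels $\alpha_1,\dots,\alpha_m$. It also has a label $\gamma_I$ for each rooted tree $I$ whose $n$ leaves carry distinct labels $\alpha_i$. Its list consists of the trees $\langle I,\gamma_I\rangle$.
\end{itemize}
Let $X$ be the boundary connected sum of these manifolds. It is again of the form $X_L$, where $L$ is the closure of the juxtaposed string links. Let $A_i$ be the sum of the spheres $S_{\alpha_i}$ of all the summands.

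\begin{lemma}\label{lem:suff}
If \eqref{dioph} has an integer solution, then $A_1,\dots,A_m$ can be pulled apart.
\end{lemma}
\begin{proof}
In $X_3$, assign to $\beta_r$ the list of $x_r$ copies of $(1,2)$ and $y_r$ copies of $(3,4)$, counted with signs. Lemma \ref{lem:subst} gives a tower of order $3$. By antisymmetry,
\[
\lambda_3=\sum_p\Bigl(\sum_{r<s}T^p_{rs}(x_ry_s-x_sy_r)-c_p\Bigr)\bigl\langle((1,2),(3,4)),p\bigr\rangle=0.
\]
Proposition \ref{prop:ST} then gives a non-repeating tower of order $4$.

Let $4\leq n\leq m-2$. Suppose that the spheres in $X_3\natural\cdots\natural X_{n-1}$ have a non-repeating tower $\mathcal W$ of order $n$. Every tree with $n+2$ leaves has the form $\langle I,(i,j)\rangle$. So Lemma \ref{lem:subst} gives a tower of order $n$ in $X_n$ with invariant $-\lambda_n(\mathcal W)$. Tube the two collections of spheres together along arcs which avoid the towers. The union of the towers has $\lambda_n=0$, so its order can be raised to $n+1$. We eventually reach order $m-1$, and Proposition \ref{prop:ST} finishes the proof.
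\end{proof}

For the converse, let $G$ be the group of upper unitriangular $5\times5$ integer matrices. Let $G=G_1\supset\dots\supset G_5=1$ be its lower central series, and let $g_i$ be the elementary matrix with entry $1$ in position $(i,i+1)$. The normal closure of each $g_i$ is abelian. We identify $G_4$ with $\Z$ by the entry in position $(1,5)$. Then $[[g_1,g_2],[g_3,g_4]]$ is a generator, and
\begin{equation}\label{comm}
[a,b]=a_{13}b_{35}-b_{13}a_{35}\qquad\text{for }a,b\in G_2.
\end{equation}
Let $Y\subset\partial X$ be the exterior of the string link, and let $\ell_h\in\pi_1Y$ be its longitudes.

\begin{lemma}\label{lem:long}
Let $q\leq4$. Suppose that $\phi:\pi_1Y\to G/G_{q+1}$ sends the meridians labelled $\alpha_i$ into $g_iG_2$ for $i\leq4$, and all other meridians into $G_2$. Then $\phi(\ell_h)$ lies in the image of $G_4$ for every $h$.

If $q=4$, there are integers $x_r,y_r$ such that, for each $p\geq5$, the sum of the values $\phi(\ell_h)$ over the components labelled $\alpha_p$ is
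\[
\pm\sum_{r<s}T^p_{rs}(x_ry_s-x_sy_r)\pm c_p,
\]
with signs independent of $p$.
\end{lemma}
\begin{proof}
A longitude of a product of string links is a product of conjugates of longitudes of the factors. Consider the factor given by a tree $t$. By Stallings' theorem \cite{Sta}, its group modulo the fifth lower central term is free nilpotent on the meridians.

Deleting a strand labelled by a leaf of $t$ makes the closure an unlink. So the longitude of $h$ dies in this nilpotent group when the meridian of any leaf of $t$ other than $h$ is killed. By uniqueness of the expansion in basic commutators, it is a product of commutators each of which contains all of these meridians.

Give $\alpha_1,\dots,\alpha_4$ degree $1$ and all other labels degree $2$. A commutator of total degree $d$ then maps into $G_d$. For each of our trees, the leaves other than $h$ have total degree at least $4$. This proves the first claim.

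If $h$ is labelled $\alpha_p$ with $p\geq5$, the total is exactly $4$ only for the trees of $X_3$ which contain $h$. For those trees only the shortest commutators survive in $G$, and they are given by Proposition \ref{prop:bing}. Let $x_r$ and $y_r$ be the entries $(1,3)$ and $(3,5)$ of the image of a meridian labelled $\beta_r$. They are invariant under conjugation, so they are the same for all factors. The second claim now follows from \eqref{comm}.
\end{proof}

\begin{lemma}\label{lem:nec}
If $A_1,\dots,A_m$ can be pulled apart, then \eqref{dioph} has an integer solution.
\end{lemma}
\begin{proof}
Represent the classes by disjoint generic immersions in the interior of $X$. Let $C$ be the complement of the first four. We have $H_*(X,C)\cong H^{4-*}(A_1\cup\dots\cup A_4)$ by duality, and the intersection form is zero. Hence $H_1C$ is free on four meridians $\mu_i$, the map $H_2C\to H_2X$ is onto, and its kernel is generated by the Clifford tori of the double points.

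We construct homomorphisms $\rho_q:\pi_1C\to G/G_q$ with $\rho_q(\mu_i)=g_i$, for $q=2,3,4$. For $q=2$ this is the abelianisation. Given $\rho_q$, the obstruction to lifting it to $G/G_{q+1}$ is a class
\[
\kappa_q\in H^2(C;G_q/G_{q+1})=\operatorname{Hom}(H_2C,G_q/G_{q+1}).
\]
The fundamental group of a Clifford torus is generated by two conjugates of some $\mu_i^{\pm1}$. Their images lift to commuting elements of $G$, so $\kappa_q$ vanishes on the torus. Thus $\kappa_q$ factors through $H_2X$.

Since $H_1Y$ is free and $H_2Y=0$, the restriction of $\rho_q$ to $\pi_1Y$ has a lift $\phi$ to $G/G_{q+1}$. The meridian of the component $h$ bounds the cocore of its handle. Its class in $H_1C$ is therefore given by the coefficients of $S_h$ in $A_1,\dots,A_4$. So, with suitable orientations of the $\mu_i$, Lemma \ref{lem:long} applies to $\phi$.

The class of $S_h$ is represented in $\partial X$ by a surface in $Y$ bounding $\ell_h$, together with the surgery disk. Hence $\kappa_q(S_h)=\phi(\ell_h)$, up to a sign independent of $h$. For $q\leq3$ it follows that $\kappa_q=0$, so $\rho_q$ lifts. Multiplying the lift by a homomorphism $H_1C\to G_q/G_{q+1}$, we arrange that it sends $\mu_i$ to $g_i$. This constructs $\rho_{q+1}$.

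Finally, $\kappa_4$ is pulled back from an aspherical space, so it vanishes on the spheres $A_5,\dots,A_m\subset C$. By Lemma \ref{lem:long}, the equations $\kappa_4(A_p)=0$ give a solution of \eqref{dioph}, after changing the sign of all $x_r$ if necessary.
\end{proof}

\begin{theorem}\label{thm:undec}
It is undecidable whether finitely many given classes in $\pi_2X_L$ can be pulled apart, even for framed links $L$ with zero linking matrix.
\end{theorem}
\begin{proof}
A diagram of $L$ and the classes $A_i$ are computable from the coefficients of \eqref{dioph}. By Lemmas \ref{lem:suff} and \ref{lem:nec}, the classes can be pulled apart if and only if \eqref{dioph} has an integer solution.
\end{proof}

\end{document}
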